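\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\op}{\mathbin{\triangleleft}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Structure racks without non-degeneracy]{On structure racks of arbitrary finite bijective solutions to the Yang--Baxter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
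We classify all finite bijective set-theoretic solutions to the Yang--Baxter equation up to isomorphism of their braid group actions. No non-degeneracy is assumed. The classes correspond bijectively to finite racks with a positive integer weight on each orbit, and the weighted rack of a solution is computable in polynomial time. This extends the structure rack and the guitar map to degenerate solutions. We deduce that every structure algebra has a rational Hilbert series and an integer growth rate; that it is Noetherian, PI, or of finite Gelfand--Kirillov dimension exactly when the solution is non-degenerate; and that every indecomposable solution of prime size is non-degenerate, hence affine.
\end{abstract}

\keywords{Yang--Baxter equation, degenerate solution, structure rack, guitar map, braid group action, structure monoid.}
\subjclass[2020]{16T25, 20F36, 20M20, 57K12.}

\maketitle

\section*{Introduction}

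Drinfel$'$d \cite{Dr} proposed studying the solutions of the \emph{Yang--Baxter equation} (YBE) that come from maps of sets. For us a \emph{solution} is a finite non-empty set $X$ with a bijection
\[r\colon X\times X\to X\times X,\qquad r(x,y)=(\sigma_x(y),\tau_y(x)),\]
such that $r_1r_2r_1=r_2r_1r_2$ on $X^3$, where $r_i$ applies $r$ in positions $i,i+1$. The maps $r_i$ define an action of the braid group $B_n$ on $X^n$. Two solutions are \emph{equivalent} if their $B_n$-sets are isomorphic for every $n$.

A solution is \emph{left} (resp.\ \emph{right}) \emph{non-degenerate} if all $\sigma_x$ (resp.\ all $\tau_y$) are bijective, and \emph{non-degenerate} if both conditions hold. Most of the theory since \cite{ESS} is developed under these hypotheses. One of its basic tools is the \emph{structure rack}: the \emph{guitar map} gives an equivalence between a non-degenerate solution and the solution $(a,b)\mapsto(b,a\op b)$ attached to a rack \cite{Sol,LYZ,LV17}. Lebed and Vendramin \cite{LV19} used this to construct finite quotients of structure groups, and showed that the left and right structure racks are isomorphic. The very definition of these racks involves inverting $\sigma_x$ or $\tau_y$.

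Degenerate solutions are abundant. They arise from higher-rank graphs \cite{Yang} and from cube complexes \cite{Vd}. In fact \emph{every} bijection $A\times B\to B\times A$ defines a solution on $A\sqcup B$ (Example~\ref{exa:theta}), so a usable list up to isomorphism cannot be expected. We show that up to equivalence there is a complete answer.

A \emph{weighted rack} $(Y,m)$ is a finite non-empty rack $(Y,\op)$ with a function $m\colon Y\to\Z_{>0}$ such that $m(a\op b)=m(a)$. It defines a solution $\Sol(Y,m)$ on the set $\{(a,i)\mid a\in Y,\ 1\le i\le m(a)\}$ by
\begin{equation}\label{eq:normal}\tag{$*$}
r\big((a,i),(b,j)\big)=
\begin{cases}
\big((b,i),(a\op b,j)\big)&\text{if }m(a)=m(b),\\
\big((b,j),(a\op b,i)\big)&\text{otherwise.}
\end{cases}
\end{equation}

\begin{mainthm}
Every solution is equivalent to $\Sol(Y,m)$ for a weighted rack $(Y,m)$, which is unique up to isomorphism.
\end{mainthm}

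The construction is explicit. The set $Y$ is a smallest possible image of a composition $\sigma_{x_1}\cdots\sigma_{x_k}$, and
\[m(x)=\#\{\,y\in X\mid \sigma_x(y)=x\,\}.\]
The theorem has the following consequences for an arbitrary solution $(X,r)$:
\begin{itemize}
\item the actions of $B_n$ on $X^n$ and on $Y^n$ have the same kernel, and the number of fixed points of a braid is a weighted count of rack colorings of its closure;
\item the structure algebra has a rational Hilbert series, with growth rate $\max m$;
\item the structure algebra is Noetherian $\Longleftrightarrow$ it is PI $\Longleftrightarrow$ it has finite Gelfand--Kirillov dimension $\Longleftrightarrow$ $(X,r)$ is non-degenerate;
\item if $(X,r)$ is indecomposable and $|X|$ is prime, then $(X,r)$ is non-degenerate, so the classification of Etingof, Guralnick, and Soloviev \cite{EGS} holds without their non-degeneracy hypothesis.
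\end{itemize}

For left non-degenerate solutions, the existence part of the theorem is the result of \cite{Sol,LYZ,LV17}. To our knowledge, the uniqueness part is new even for racks. The closest earlier result allowing degenerate solutions is due to Lechner, Pennig, and Wood \cite{LPW}. They classified \emph{involutive} unitary $R$-matrices, up to equivalence of the \emph{linear} representations of the symmetric groups, by pairs of Young diagrams. Non-involutive unitary $R$-matrices were studied with operator algebras by Conti and Lechner \cite{CL}. Our proofs are finite and combinatorial. They borrow two known devices: Friedman's averaging argument from the road coloring problem \cite{Fr}, and Lov\'asz's recognition of finite structures by counting morphisms \cite{Lov}.

Section~\ref{s:words} fixes notation and discusses the solutions $\Sol(Y,m)$. Section~\ref{s:minimal} studies compositions of the maps $\sigma_x$ with minimal image. The existence part of the Main Theorem is proved in Section~\ref{s:racks}, and the uniqueness part in Section~\ref{s:unique}. Section~\ref{s:applications} is devoted to applications.

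\section{Braid group actions and weighted racks}\label{s:words}

Let $(X,r)$ be a solution. We write elements of $X^n$ as words, and denote by $s_i$ the generator of $B_n$ acting as $r_i$. For $u\in X^k$ and $v\in X^n$, apply to $uv$ the positive braid which crosses the first $k$ strands with the last $n$ strands. This extends $r$ to \emph{bijections}
\[r\colon X^k\times X^n\to X^n\times X^k,\qquad r(u,v)=(\sigma_u(v),\tau_v(u)).\]
For the empty word $u$, the map $\sigma_u$ is the identity. Splitting a block of strands in two gives
\begin{equation}\label{eq:split}
\sigma_{uu'}=\sigma_u\sigma_{u'},\qquad\qquad \sigma_u(vv')=\sigma_u(v)\,\sigma_{\tau_v(u)}(v').
\end{equation}
Sliding braids $\alpha\in B_k$ and $\beta\in B_n$ through the crossing gives
\[r(\alpha u,\beta v)=(\beta\sigma_u(v),\alpha\tau_v(u)).\]
Thus $\sigma_u$ preserves lengths, sends prefixes to prefixes, commutes with the braid group actions, and depends only on the $B_k$-orbit of $u$. Since the words $uv$ and $\sigma_u(v)\tau_v(u)$ lie in the same orbit, we obtain
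\begin{equation}\label{eq:action}
\sigma_u\sigma_v=\sigma_{\sigma_u(v)}\sigma_{\tau_v(u)}.
\end{equation}

The \emph{mirror} of $(X,r)$ is the solution $r^{op}(x,y)=(\tau_x(y),\sigma_y(x))$ on $X$. Up to reversal of words, passing to the mirror exchanges the extended maps $\sigma$ and $\tau$.

\begin{lem}\label{lem:mirror}
A solution is equivalent to its mirror.
\end{lem}

\begin{proof}
Reversal of words in $X^n$ intertwines $r^{op}_i$ with $r_{n-i}$. The half twist $\Delta\in B_n$ satisfies $\Delta s_{n-i}=s_i\Delta$. So reversal followed by $\Delta$ intertwines $r_i^{op}$ with $r_i$.
\end{proof}

A binary operation $\op$ on a finite set $Y$ is a \emph{rack} operation if the maps $a\mapsto a\op b$ are bijective and $(a\op b)\op c=(a\op c)\op(b\op c)$. Equivalently,
\[r_{\op}(a,b)=(b,a\op b)\]
is a solution. We always let $B_n$ act on $Y^n$ through $r_\op$. Every rack satisfies
\begin{equation}\label{eq:square}
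a\op(b\op b)=a\op b,
\end{equation}
as one sees by writing $a=c\op b$ and using self-distributivity.

Let $(Y,m)$ be a weighted rack. For $y=(y_1,\dots,y_n)\in Y^n$ put
\[m(y)=m(y_1)\cdots m(y_n).\]
This function is constant on each $B_n$-orbit $o$, so we may write $m(o)$.

\begin{defn}
An \emph{$m$-covering} of $Y^n$ is a $B_n$-equivariant map $\Pi\colon Z\to Y^n$ which is injective on every orbit and satisfies $|\Pi^{-1}(y)|=m(y)$ for all $y\in Y^n$.
\end{defn}

\begin{lem}\label{lem:covering}
If $Z\to Y^n$ is an $m$-covering, then the $B_n$-set $Z$ is the disjoint union of $m(o)$ copies of each orbit $o\subseteq Y^n$. In particular, for every subgroup $H\le B_n$, the sets of fixed points satisfy
\[|Z^H|=\sum_{y\in (Y^n)^H}m(y).\]
\end{lem}

\begin{proof}
Each orbit of $Z$ is mapped isomorphically onto an orbit of $Y^n$. The number of orbits lying over $o$ is therefore the size of the fiber over a point of $o$.
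\end{proof}

\begin{pro}\label{pro:normal}
Formula \eqref{eq:normal} defines a solution, and forgetting the second coordinates is an $m$-covering $\Sol(Y,m)^n\to Y^n$.
\end{pro}

\begin{proof}
Call $i$ the label of the letter $(a,i)$. A word of length $n$ is encoded by its projection $y\in Y^n$ together with, for each $k$, the sequence of labels on its letters of weight $k$, read from left to right. By \eqref{eq:normal}, the map $r_i$ acts on $y$ through $r_\op$ and leaves all these sequences unchanged. Both assertions follow.
\end{proof}

Here are two families of degenerate solutions to keep in mind.

\begin{exa}\label{exa:theta}
Let $A,B$ be non-empty finite sets, and $\theta\colon A\times B\to B\times A$ any bijection. On $X=A\sqcup B$, let $r$ be $\theta$ on $A\times B$, $\theta^{-1}$ on $B\times A$, and the identity on $A\times A$ and $B\times B$. On $A\times B\times A$ and $B\times A\times B$, both sides of the YBE are the identity. On the other mixed triples, both sides move the odd letter past the other two. So $r$ is an involutive solution. It is degenerate as soon as $|X|>2$.
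\end{exa}

\begin{exa}\label{exa:psi}
Take a finite rack $T$, a finite set $S$, and arbitrary automorphisms $\psi_{s,t}\in\Aut(T)$ for $s,t\in S$. On $X=S\times T$ put
\[r\big((s,a),(t,b)\big)=\big((s,\psi_{s,t}(b)),\,(t,\psi_{s,t}^{-1}(a)\op b)\big).\]
In a word $(t_1,a_1)\cdots(t_n,a_n)$, replace $a_i$ with $\psi_{t_1,t_2}\cdots\psi_{t_{i-1},t_i}(a_i)$. In these coordinates $r_i$ fixes $(t_1,\dots,t_n)$ and acts on $T^n$ through $r_\op$. So $r$ is a solution, equivalent to $\Sol(T,m)$ with constant weight $m=|S|$.
\end{exa}

\section{Minimal words}\label{s:minimal}

Fix a solution $(X,r)$.

\begin{defn}
A word $w$ is \emph{$n$-minimal} if $|\sigma_w(X^i)|\le|\sigma_{w'}(X^i)|$ for all words $w'$ and all $1\le i\le n$.
\end{defn}

The image of a composition of maps is no larger than the image of any of its factors. Hence $n$-minimal words exist: concatenate words realizing the minima for $i=1,\dots,n$. For the same reason, if $w$ is $n$-minimal, then so is $pwq$ for all words $p,q$. Consequently, for an $n$-minimal $w$, any word $p$, and any $i\le n$,
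\begin{gather}
\sigma_{wp}(X^i)=\sigma_w(X^i),\label{eq:M1}\\
\sigma_p\text{ is injective on }\sigma_w(X^i).\label{eq:M2}
\end{gather}

The bijectivity of $r$ forces the minimal images to cover everything.

\begin{lem}\label{lem:cover}
Every $u\in X^n$ belongs to $\sigma_w(X^n)$ for some $n$-minimal word $w$.
\end{lem}

\begin{proof}
Fix an $n$-minimal word $w_0$ of length $\ell\ge1$. Cut a word of length $k\ell$ into $k$ blocks of length $\ell$. If one of the blocks is $w_0$, then the word is $n$-minimal. So the number of pairs $(w,v)\in X^{k\ell}\times X^n$ with $w$ not $n$-minimal is at most
\[(1-|X|^{-\ell})^k\,|X|^{k\ell+n},\]
which is less than $|X|^{k\ell}$ for large $k$. On the other hand, $r$ is a bijection from $X^{k\ell}\times X^n$ to $X^n\times X^{k\ell}$. So exactly $|X|^{k\ell}$ pairs satisfy $\sigma_w(v)=u$, and for one of them $w$ is $n$-minimal.
\end{proof}

\begin{lem}\label{lem:diagonal}
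For every $u\in X^n$ there are $v,z\in X^n$ with $\sigma_u(v)=u$ and $\tau_u(z)=u$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cover}, $u=\sigma_w(u')$ with $w$ $n$-minimal. Relation \eqref{eq:action} gives $\sigma_u\sigma_{\tau_{u'}(w)}=\sigma_{wu'}$. By \eqref{eq:M1}, the image of $X^n$ under this map is $\sigma_w(X^n)$, which contains $u$. Hence $u\in\sigma_u(X^n)$. The second assertion is the first one for the mirror solution and the reversed word.
\end{proof}

\begin{defn}
The \emph{weight} of $x\in X$ is $m(x)=\#\{\,y\in X\mid\sigma_x(y)=x\,\}$.
\end{defn}

By Lemma~\ref{lem:diagonal}, all weights are positive. They turn out to be the sizes of the fibers of the minimal maps. The first step of the next proof is Friedman's argument \cite{Fr}.

\begin{pro}\label{pro:weights}
For all $x\in X$ and all words $p$, one has $m(\sigma_p(x))=m(x)$. If $w$ is $1$-minimal and $a\in\sigma_w(X)$, then for every word $p$,
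\[\#\{\,x\in X\mid\sigma_{wp}(x)=a\,\}=m(a).\]
\end{pro}

\begin{proof}
Let $w$ be $1$-minimal, and put $Y=\sigma_w(X)$. For $a\in Y$, denote the left-hand side above by $f_a(p)$.

We first show that $f_a(p)$ does not depend on $p$. Since $r$ is bijective, the map $(x,y)\mapsto\sigma_x(y)$ takes each value exactly $|X|$ times. Hence
\[\sum_{x\in X}f_a(px)=|X|\,f_a(p).\]
Choose $p$ with $f_a(p)$ maximal. This identity and induction give $f_a(pq)=f_a(p)$ for all words $q$. By \eqref{eq:M2}, $\sigma_{wp}$ permutes $Y$, so $\sigma_{wp}^N\sigma_w=\sigma_w$ for some $N\ge1$. Therefore
\[f_a(q)=f_a\big(p(wp)^{N-1}wq\big)=f_a(p)\]
for all $q$. Denote this common value by $f_a$.

Next we claim that for all $x,y\in X$,
\begin{equation}\label{eq:detect}
\sigma_w\sigma_x(y)=\sigma_w(x)\quad\Longleftrightarrow\quad\sigma_x(y)=x.
\end{equation}
By Lemma~\ref{lem:cover}, the word $xy$ lies in $\sigma_{w'}(X^2)$ for some $2$-minimal $w'$. This set is stable under $r$, so it also contains $\sigma_x(y)\tau_y(x)$. The first letters $x$ and $\sigma_x(y)$ of these two words thus lie in $\sigma_{w'}(X)$. On this set $\sigma_w$ is injective by \eqref{eq:M2}, which proves the claim.

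Counting the elements $y$ in \eqref{eq:detect}, we get
\begin{equation}\label{eq:mf}
m(x)=f_{\sigma_w(x)}(x)=f_{\sigma_w(x)}.
\end{equation}
The word $wp$ is also $1$-minimal, and by the first step $\sigma_{wp}$ has the same fiber sizes over $Y$ as $\sigma_w$. Applying \eqref{eq:mf} first to $wp$ and then to $w$ yields
\[m(x)=f_{\sigma_w\sigma_p(x)}=m(\sigma_p(x)).\]
Finally, for $a=\sigma_w(x)$ we obtain $f_a=m(x)=m(a)$.
\end{proof}

\section{Structure racks for arbitrary solutions}\label{s:racks}

The formula for the guitar map makes sense for any solution. We use its left-handed version
\[J\colon X^n\to X^n,\qquad J(x_1\cdots x_n)=\big(x_1,\ \sigma_{x_1}(x_2),\ \dots,\ \sigma_{x_1\cdots x_{n-1}}(x_n)\big).\]
For $n\ge2$ it is bijective only if the solution is left non-degenerate. We will see that it is nevertheless injective on every minimal image.

\begin{lem}\label{lem:Jsigma}
For all words $w$ and $x_1\cdots x_n$, one has
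\[J\sigma_w(x_1\cdots x_n)=\big(\sigma_w(x_1),\ \sigma_{wx_1}(x_2),\ \dots,\ \sigma_{wx_1\cdots x_{n-1}}(x_n)\big).\]
\end{lem}

\begin{proof}
Put $p=x_1\cdots x_{i-1}$. By \eqref{eq:split}, the word $\sigma_w(x_1\cdots x_n)$ starts with $\sigma_w(p)$, followed by the letter $\sigma_{\tau_p(w)}(x_i)$. So the $i$th entry on the left is $\sigma_{\sigma_w(p)}\sigma_{\tau_p(w)}(x_i)$. By \eqref{eq:action}, this equals $\sigma_{wp}(x_i)$.
\end{proof}

\begin{pro}\label{pro:guitar}
If $w$ is $n$-minimal and $Y=\sigma_w(X)$, then $J$ restricts to a bijection $\sigma_w(X^n)\to Y^n$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:Jsigma}, $J$ maps $\sigma_w(X^n)$ into $Y^n$. Given $y\in Y^n$, relation \eqref{eq:M1} allows us to choose $x_1,x_2,\dots$ successively so that $\sigma_{wx_1\cdots x_{i-1}}(x_i)=y_i$. This proves surjectivity.

Suppose that two distinct words in $\sigma_w(X^n)$ have the same image under $J$. Let $pa$ and $pb$ be their shortest distinct prefixes, where $a\ne b$ are letters, and let $i$ be the length of these prefixes. Then $pa,pb\in\sigma_w(X^i)$, and comparing the $i$th entries of the images gives $\sigma_p(a)=\sigma_p(b)$. In particular $p$ is non-empty. By Lemma~\ref{lem:diagonal}, there is a word $z$ with $\tau_p(z)=p$. Now \eqref{eq:split} gives
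\[\sigma_z(pa)=\sigma_z(p)\,\sigma_p(a)=\sigma_z(p)\,\sigma_p(b)=\sigma_z(pb),\]
which contradicts \eqref{eq:M2}.
\end{proof}

Now fix a $2$-minimal word $w$, and put $Y=\sigma_w(X)$. The set $\sigma_w(X^2)$ is stable under $r$, and $J$ identifies it with $Y^2$. So $r$ is transported to a bijection of $Y^2$. The second entry of $J(xy)$ and the first entry of $Jr(xy)$ are both $\sigma_x(y)$. Hence this bijection has the form $r_\op(a,b)=(b,a\op b)$ for a binary operation $\op$ on $Y$:
\begin{equation}\label{eq:rackdef}
Jr(u)=r_\op J(u)\qquad\text{for all }u\in\sigma_w(X^2).
\end{equation}
Note that the same word $w$ serves for all $n$ in the next theorem.

\begin{thm}\label{thm:existence}
The operation $\op$ and the restriction of $m$ make $Y$ a weighted rack. For every $n$, the map
\[\Pi=J\sigma_w\colon X^n\to Y^n\]
is an $m$-covering. In particular, $(X,r)$ is equivalent to $\Sol(Y,m)$.
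\end{thm}

\begin{proof}
\emph{Fibers.} By Lemma~\ref{lem:Jsigma}, $\Pi(x_1\cdots x_n)=y$ means that $\sigma_{wx_1\cdots x_{i-1}}(x_i)=y_i$ for all $i$. Once $x_1,\dots,x_{i-1}$ are chosen, Proposition~\ref{pro:weights} leaves exactly $m(y_i)$ choices for $x_i$. Thus $|\Pi^{-1}(y)|=m(y_1)\cdots m(y_n)$. In particular, $\Pi$ is surjective.

\emph{Equivariance.} Write a word as $p\,xx'\,q$, with the letters $x,x'$ in positions $i,i+1$. Applying $r_i$ does not change the first $i-1$ entries of its image under $\Pi$. It does not change the entries beyond position $i+1$ either, since $\sigma_{xx'}=\sigma_{r(xx')}$. By Lemma~\ref{lem:Jsigma}, the entries in positions $i,i+1$ form the pair $J(u)$, where
\[u=\sigma_{wp}(xx')\in\sigma_w(X^2).\]
As $\sigma_{wp}$ commutes with $r$, applying $r_i$ replaces $u$ with $r(u)$. So \eqref{eq:rackdef} yields $\Pi r_i=(r_\op)_i\Pi$.

\emph{Rack axioms.} Since $\Pi\colon X^3\to Y^3$ is surjective, the bijection $r_\op$ inherits the YBE from $r$. So $(Y,\op)$ is a rack. The bijection $r$ maps the fiber over $(a,b)$ onto the fiber over $(b,a\op b)$. Hence $m(a)m(b)=m(b)m(a\op b)$, that is, $m(a\op b)=m(a)$.

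\emph{Injectivity on orbits.} Let $u\in X^n$. By Lemma~\ref{lem:cover}, $u$ lies in $Z=\sigma_{w'}(X^n)$ for some $n$-minimal $w'$. The set $Z$ is $B_n$-stable, so it contains the orbit of $u$. By \eqref{eq:M2}, $\sigma_w$ is injective on $Z$. The word $ww'$ is $n$-minimal, so by Proposition~\ref{pro:guitar}, $J$ is injective on $\sigma_w(Z)=\sigma_{ww'}(X^n)$. Thus $\Pi$ is injective on $Z$.

The last assertion now follows from Lemma~\ref{lem:covering} and Proposition~\ref{pro:normal}.
\end{proof}

\begin{defn}
We call $(Y,m)$ the \emph{weighted structure rack} of $(X,r)$.
\end{defn}

Its isomorphism class does not depend on $w$, by Theorem~\ref{thm:unique} below.

\begin{exa}
For a left non-degenerate solution, the empty word is $n$-minimal for all $n$. We get $Y=X$, $m=1$, $\Pi=J$, and $a\op b=\sigma_b\tau_{\sigma_a^{-1}(b)}(a)$. This is the left structure rack of \cite{LV19}, written as a right rack.
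\end{exa}

\begin{exa}
In Example~\ref{exa:theta}, the map $\sigma_a$ is constant on $A$ for $a\in A$, and similarly for $B$. All maps $\sigma_x$ preserve $A$ and $B$. So $Y$ consists of one element of $A$ and one of $B$. It is a trivial rack, with weights $|A|$ and $|B|$. In general the subset $Y^2$ of $X^2$ is not stable under $r$.
\end{exa}

\begin{rem}
The weighted structure rack is computable in time polynomial in $|X|$. Start with the empty word $w$. As long as two distinct elements of $\sigma_w(X^i)$, $i\le2$, are identified by some $\sigma_p$, replace $w$ with $pw$. Finding $p$ is a search for a path to the diagonal in a directed graph on $X^i\times X^i$. The process stops after at most $|X|+|X|^2$ steps. Then $|\sigma_w(X^i)|=|\sigma_{w'w}(X^i)|\le|\sigma_{w'}(X^i)|$ for all $w'$, so $w$ is $2$-minimal.
\end{rem}

\section{Recovering a weighted rack from its braid group actions}\label{s:unique}

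We will express the number of rack morphisms $Q\to Y$ through fixed points of subgroups of braid groups. The starting point is a braid that tests the equality of two entries, at the cost of one auxiliary strand.

\begin{lem}\label{lem:test}
For $1\le i<j<l\le n$ there is a braid $\varepsilon_{ijl}\in B_n$ with the following property. For any rack $Y$, a tuple $y\in Y^n$ is fixed by $\varepsilon_{ijl}$ if and only if
\[y_j=y_i\qquad\text{and}\qquad y_l=y_i\op y_i.\]
\end{lem}

\begin{proof}
On $Y^3$ one has
\[s_1(a,b,c)=(b,a\op b,c),\qquad s_2(a,b,c)=(a,c,b\op c).\]
These triples coincide if and only if $b=a$, $c=a\op a$, and $c=a\op c$. The third condition follows from the second by \eqref{eq:square}.

The map $r_\op$ moves its right entry to the left without changing it. So we can move the $j$th entry to position $i+1$, and then the $l$th entry to position $i+2$. This gives a braid $\gamma$, independent of $Y$, such that $\gamma y$ has the entries $y_i,y_j,y_l$ in positions $i,i+1,i+2$. Take $\varepsilon_{ijl}=\gamma^{-1}s_{i+1}^{-1}s_i\gamma$.
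\end{proof}

If $i<k$ and $k+1<l$, it follows that $s_k^{-1}\varepsilon_{i,k+1,l}\,s_k$ fixes $y$ if and only if
\begin{equation}\label{eq:test2}
y_k\op y_{k+1}=y_i\qquad\text{and}\qquad y_l=y_i\op y_i.
\end{equation}

\begin{lem}\label{lem:homcount}
Let $Q$ be a finite rack, and $e\colon Q\to\Z_{\ge0}$ any function. There are an integer $n$ and a subgroup $H\le B_n$ such that, for every weighted rack $(Y,m)$,
\[\sum_{y\in(Y^n)^H}m(y)=\sum_{\varphi\in\Hom(Q,Y)}\ \prod_{q\in Q}m(\varphi(q))^{5|Q|+1+2e(q)}.\]
Here $\Hom(Q,Y)$ is the set of all rack morphisms.
\end{lem}

\begin{proof}
We lay out the $n$ positions from left to right as follows:
\begin{enumerate}
\item one \emph{main} position for each $q\in Q$;
\item for each $(a,b)\in Q^2$, two consecutive positions, called a \emph{copy} of $a$ and a \emph{copy} of $b$;
\item for each $q\in Q$, $e(q)$ further copies of $q$;
\item one \emph{auxiliary} position for each of the conditions below.
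\end{enumerate}
For $y\in Y^n$, let $\varphi(q)$ be its entry in the main position of $q$. We impose two kinds of conditions. First, for each copy of each $q$, the entry there equals $\varphi(q)$. Second, for each $(a,b)\in Q^2$ with positions $k,k+1$, we require $y_k\op y_{k+1}=\varphi(a\op b)$.

Each condition refers to exactly one main position, say that of $q$. We require in addition that its auxiliary entry be $\varphi(q)\op\varphi(q)$. By Lemma~\ref{lem:test} and \eqref{eq:test2}, each condition together with this requirement says that $y$ is fixed by a certain braid, independent of $Y$. Let $H$ be generated by these braids. Then $y\mapsto\varphi$ is a bijection from $(Y^n)^H$ to $\Hom(Q,Y)$.

It remains to compute $m(y)$. Each $q$ has one main position and $2|Q|+e(q)$ copies, each copy with its auxiliary position. There are $|Q|$ further auxiliary positions attached to $q$, one for each pair $(a,b)$ with $a\op b=q$. All these $5|Q|+1+2e(q)$ entries have weight $m(\varphi(q))$.
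\end{proof}

\begin{thm}\label{thm:unique}
If the solutions $\Sol(Y,m)$ and $\Sol(Y',m')$ are equivalent, then the weighted racks $(Y,m)$ and $(Y',m')$ are isomorphic.
\end{thm}

\begin{proof}
Fix a finite rack $Q$. Isomorphic $B_n$-sets have the same number of $H$-fixed points for every $H\le B_n$. By Lemma~\ref{lem:covering} and Proposition~\ref{pro:normal}, the sums in Lemma~\ref{lem:homcount} therefore agree for $(Y,m)$ and $(Y',m')$, for every $e$.

Group the morphisms $\varphi$ according to the function $\mu=m\varphi\colon Q\to\Z_{>0}$. For distinct $\mu$, the maps $e\mapsto\prod_q\mu(q)^{2e(q)}$ are distinct characters of the monoid $\Z_{\ge0}^Q$, so they are linearly independent. Hence every weighted rack $(Q,\mu)$ has the same number of weight-preserving morphisms to $(Y,m)$ as to $(Y',m')$.

We conclude as in \cite{Lov}. A weight-preserving morphism is the quotient map by its kernel congruence, followed by an injective weight-preserving morphism. By induction on $|Q|$, the numbers of injective weight-preserving morphisms from $(Q,\mu)$ to $(Y,m)$ and to $(Y',m')$ agree as well. Taking $Q=Y$ and $Q=Y'$, we see that each of our two finite weighted racks embeds into the other.
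\end{proof}

Theorems \ref{thm:existence} and \ref{thm:unique} prove the Main Theorem. Combining it with Lemma~\ref{lem:mirror}, we extend the comparison of left and right structure racks from \cite{LV19} to all solutions.

\begin{cor}\label{cor:mirror}
Two solutions are equivalent if and only if their weighted structure racks are isomorphic. In particular, a solution and its mirror have isomorphic weighted structure racks.
\end{cor}

\begin{exa}
Equivalence classes of solutions of size $N$ correspond to weighted racks of total weight $N$. For $N=3$ there are eight: the six racks of size $3$, the trivial rack with weights $1,2$, and the one-element rack of weight $3$. There are $2^{(1/4+o(1))N^2}$ racks of size $N$ \cite{Bl,AR}, so the same estimate holds for the number of equivalence classes. By contrast, Example~\ref{exa:theta} alone gives $2^{(1/2+o(1))N^2\log_2N}$ isomorphism classes.
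\end{exa}

\section{Applications}\label{s:applications}

In this section $(X,r)$ is a solution with weighted structure rack $(Y,m)$, and $K$ is a field. We begin with consequences that only use the shape of the $B_n$-sets.

\begin{cor}\label{cor:braids}
\leavevmode
\begin{enumerate}
\item The actions of $B_n$ on $X^n$ and on $Y^n$ have the same kernel.
\item The solution $r$ is involutive if and only if $Y$ is a trivial rack. So involutive solutions of size $N$ are classified, up to equivalence, by the partitions of $N$.
\item A braid $\beta\in B_n$ has exactly $\sum m(y)$ fixed points in $X^n$, where the sum runs over all $y\in Y^n$ with $\beta y=y$, that is, over the $Y$-colorings of the closure of $\beta$.
\item For $q\in K^\times$, the Nichols algebra of $(KX,q\,r)$ is finite-dimensional if and only if that of $(KY,q\,r_\op)$ is.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:existence} and Lemma~\ref{lem:covering}, $X^n$ is a union of copies of the orbits of $Y^n$, each occurring at least once. This gives (1) and (3). Assertion (2) follows from (1) with $n=2$, since $r_\op^2=\Id$ means $a\op b=a$ for all $a,b$.

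For (4), recall that the degree $n$ component of a Nichols algebra is the image of a fixed element of $KB_n$, the quantum symmetrizer. By the same decomposition, this element acts as zero on $(KX)^{\otimes n}$ if and only if it does so on $(KY)^{\otimes n}$.
\end{proof}

The \emph{structure monoid} of $(X,r)$ is
\[M_{(X,r)}=\langle\,X\mid xy=\sigma_x(y)\tau_y(x)\text{ for all }x,y\in X\,\rangle,\]
and $K[M_{(X,r)}]$ is its \emph{structure algebra}. The elements of degree $n$ of the monoid are the $B_n$-orbits in $X^n$. Let $h_n$ be their number.

\begin{thm}\label{thm:hilbert}
Let $D\ge1$ be a common multiple of the orders of the permutations $a\mapsto a\op b$ of $Y$. There is a polynomial $P\in\Z[t]$ such that
\[\sum_{n\ge0}h_nt^n=\frac{P(t)}{\prod_{b\in Y}\big(1-(m(b)t)^D\big)}.\]
Moreover, $\lim_{n\to\infty}h_n^{1/n}=\max m$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:covering}, $h_n=\sum_o m(o)$, summed over the orbits $o\subseteq Y^n$. Give the algebra $A=K[M_{(Y,r_\op)}]$ the multigrading which counts the letters of each weight, with a variable $t_k$ for the weight $k$. Then $\sum h_nt^n$ is obtained from the Hilbert series of $A$ by the substitution $t_k=kt$.

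We argue as in the construction of finite quotients in \cite{LV19}. The relations $ab=b(a\op b)$ show that each $b^D$ is central. They also allow us to move any letter to the left without changing it. A word of length greater than $|Y|(D-1)$ contains some letter $b$ at least $D$ times. Moving these occurrences to the front, starting with the leftmost one, we write it as $b^D$ times a shorter word.

So $A$ is a finitely generated graded module over a polynomial ring in $|Y|$ variables, which act as the elements $b^D$. By the Hilbert--Serre theorem, its Hilbert series is a polynomial with integer coefficients divided by $\prod_{b}(1-t_{m(b)}^D)$. This proves the formula.

It also shows that the number of orbits in $Y^n$ grows polynomially. Each orbit contributes at most $(\max m)^n$ to $h_n$. The orbit of $(b,\dots,b)$, for $b$ of maximal weight, contributes exactly that amount.
\end{proof}

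For non-degenerate solutions, Jespers, Kubat, and Van Antwerpen \cite{JKV} proved that the structure algebra is a left and right Noetherian PI algebra of finite Gelfand--Kirillov dimension. We now show that each of these properties characterizes non-degeneracy. The equivalence of the first two conditions below is due to Rump \cite{Ru} for involutive solutions, and to Castelli, Catino, and Stefanelli \cite{CCS} in general. We obtain it again along the way.

\begin{thm}\label{thm:alternative}
For a solution $(X,r)$, the following conditions are equivalent:
\begin{enumerate}
\item $(X,r)$ is left non-degenerate;
\item $(X,r)$ is right non-degenerate;
\item for each $x\in X$, there is at most one $y\in X$ with $\sigma_x(y)=x$;
\item $M_{(X,r)}$ has no free submonoid of rank two;
\item $K[M_{(X,r)}]$ has finite Gelfand--Kirillov dimension;
\item $K[M_{(X,r)}]$ satisfies a polynomial identity;
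\item $K[M_{(X,r)}]$ is left or right Noetherian.
\end{enumerate}
\end{thm}

\begin{proof}
Condition (1) means that $Y=X$. Since $\sum_{a\in Y}m(a)=|X|$, this says that $m=1$ on $Y$. As $m(x)=m(\sigma_w(x))$, it is equivalent to $m=1$ on $X$, which is (3). Condition (2) is condition (1) for the mirror. So $(1)\Leftrightarrow(2)$ by Corollary~\ref{cor:mirror}.

These conditions imply (5), (6), and (7) by \cite{JKV}. Each of (5) and (6) implies (4). By a theorem of Stephenson and Zhang \cite{SZ}, a left or right Noetherian graded algebra with finite-dimensional components cannot have exponential growth. So (7) implies $\max m=1$ by Theorem~\ref{thm:hilbert}, and hence implies (3).

It remains to prove $(4)\Rightarrow(3)$. Suppose that some letter has weight $k\ge2$. On the set of letters of weight $k$, draw an arrow $x\to y$ whenever $\sigma_x(y)=x$. By Proposition~\ref{pro:weights}, this equation forces $m(y)=m(x)$, so exactly $k$ arrows leave each vertex. Choose a vertex $x$ in a strongly connected component that no arrow leaves. There are two closed walks at $x$ which start with different arrows. Repeating them, we may assume that they have the same length, at least $2$. Let $p\ne q$ be the words listing their vertices, without the final return to $x$.

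Any product of copies of $p$ and $q$ lists the vertices of a walk starting at $x$. Its image under $J$ is therefore $(x,\dots,x)$. By Lemma~\ref{lem:Jsigma}, its image under $\Pi$ is $(\sigma_w(x),\dots,\sigma_w(x))$. Since $\Pi$ is injective on orbits, distinct products represent distinct elements of $M_{(X,r)}$. So $p$ and $q$ generate a free submonoid.
\end{proof}

A solution is \emph{decomposable} if $X$ is the disjoint union of two non-empty subsets $Z_1,Z_2$ with $r(Z_i\times Z_i)=Z_i\times Z_i$, and \emph{indecomposable} otherwise.

\begin{thm}\label{thm:indecomposable}
Put $X_k=\{x\in X\mid m(x)=k\}$. Then $r(X_k\times X_l)=X_l\times X_k$ for all $k,l$, and $k$ divides $|X_k|$. If $(X,r)$ is indecomposable, then $m$ is constant and $|X|=m\,|Y|$. In particular, an indecomposable solution of prime size is non-degenerate.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Jsigma} and Proposition~\ref{pro:weights}, the $i$th entries of $u$ and of $\Pi(u)$ have the same weight. The map $r_\op$ exchanges the weights of its two entries, hence so does $r$. The map $\sigma_w$ sends $X_k$ onto $Y\cap X_k$, with fibers of size $k$. This proves the first sentence.

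If $m$ is not constant, then a non-empty $X_k$ and its complement form a decomposition. This proves the second one.

Finally, let $(X,r)$ be indecomposable of prime size. Then $m=1$ or $|Y|=1$. In the latter case $r=\Id$ by Corollary~\ref{cor:braids}, and this solution is decomposable. So $m=1$, and Theorem~\ref{thm:alternative} applies.
\end{proof}

Etingof, Guralnick, and Soloviev \cite{EGS} proved that every indecomposable non-degenerate solution of prime size $p$ is affine, that is, isomorphic to a solution on $\Z/p\Z$ given by an affine map of $(\Z/p\Z)^2$. Hence:

\begin{cor}
Every indecomposable solution of prime size is affine.
\end{cor}

\begin{rem}
The group-theoretic results of \cite{LV19}, unlike the structure rack, do need non-degeneracy. The structure groups in Example~\ref{exa:theta} are the fundamental groups of one-vertex square complexes, with one square for each element of $A\times B$. For the flip $\theta$ one gets a product of two free groups, and for other bijections one gets groups that are not residually finite \cite{BK}. All these solutions are equivalent once $|A|$ and $|B|$ are fixed.
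\end{rem}

We end with two problems that the Main Theorem leaves open. The first extends a question of Lebed and Vendramin \cite{LV19}. Examples \ref{exa:theta} and \ref{exa:psi} show two kinds of freedom that an answer must accommodate.

\begin{question}
Is there a construction producing all solutions with a given weighted structure rack?
\end{question}

\begin{question}
When do two weighted racks give isomorphic complex linear representations of $B_n$ for all $n$?
\end{question}

\end{document}
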